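\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{exos}[thm]{Examples}
\newcommand{\hb}{\mathrm H_{\mathrm b}}
\newcommand{\hcb}{\mathrm H_{\mathrm{cb}}}
\newcommand{\cc}{\mathcal C}
\newcommand{\cb}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\bs}{\backslash}
\newcommand{\Z}{\mathbf Z}
\begin{document}

\title[Measure equivalence to products]{Measure equivalence to products and locally compact completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the countable groups that are measure equivalent to a product $\Gamma_1\times\dots\times\Gamma_n$, where each $\Gamma_i$ is in the Monod--Shalom class $\cc$ or is nonamenable and bi-exact. Up to finite index and finite kernel, they are exactly the lattices in products $G_1\times\dots\times G_n$ of locally compact groups with $G_i$ measure equivalent to $\Gamma_i$. The proof also gives (a) a description of all actions weakly orbit equivalent to an irreducible action of the product, with no mixing assumption; (b) superrigidity against mildly mixing actions, with no irreducibility assumption; (c) a structure theorem for groups with amenable radicals.
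\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Monod and Shalom \cite{MS} discovered that products of negatively curved groups are remarkably rigid in measurable group theory. Their theorems compare such a product $\Gamma$ with a second group $\Lambda$ under one of two restrictions. Either $\Lambda$ is itself given as a product, or $\Gamma$ acts irreducibly and $\Lambda$ acts in a mildly mixing way. We remove these restrictions and find all the groups $\Lambda$ that occur. The factors of $\Gamma$ can be chosen freely from the following list.

\begin{exos}\label{exos}
(i) Nonelementary hyperbolic groups, and more generally acylindrically hyperbolic groups. (ii) Nonamenable bi-exact groups, such as $\Z^2\rtimes\mathrm{SL}_2(\Z)$ and $\Z\wr F_2$.
\end{exos}

The properties that we use are these.

\begin{notation}
The class $\cc$ of \cite{MS} consists of the countable groups $Q$ with $\hb^2(Q,\pi)\neq0$ for some mixing unitary representation $\pi$ on a separable Hilbert space. We write $\cb$ for the class of nonamenable countable groups $Q$ admitting a map $b:Q\to\Prob(Q)$ such that
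\begin{equation}\label{eq:b}
\lim_{x\to\infty}\|b(sxt)-s\,b(x)\|_1=0\qquad(s,t\in Q).
\end{equation}
\end{notation}

The groups in (i) belong to $\cc$ \cite{MS,HO}, and those in (ii) to $\cb$ \cite[Ch.~15]{BO}, \cite{Oz}. All groups in $\cc\cup\cb$ are nonamenable. We abbreviate measure equivalent to ME and locally compact second countable to lcsc. Measure equivalence of unimodular lcsc groups is recalled in Section~\ref{sec:disc}.

\begin{thm}[ME classification -- products]\label{thm:ME}
Let $\Gamma_1,\dots,\Gamma_n\in\cc\cup\cb$. For a countable group $\Lambda$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\Lambda$ is ME to $\Gamma_1\times\dots\times\Gamma_n$.
\item[(ii)] There are a subgroup $\Lambda_0<\Lambda$ of index at most $n!$, unimodular lcsc groups $G_i$ with $G_i$ ME to $\Gamma_i$, and a homomorphism
\[\rho:\Lambda_0\longrightarrow G_1\times\dots\times G_n\]
whose kernel is finite and whose image is a lattice.
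\end{enumerate}
One can arrange that the lattice projects densely to each $G_i$. One can also arrange that, whenever $\Gamma_i\in\cc$, the group $G_i$ is either totally disconnected or a finite extension of a connected simple Lie group of rank one.
\end{thm}

To our knowledge this is new already for $F_2\times F_2$. That case also shows why nondiscrete groups must appear: the ME class of $F_2\times F_2$ contains $\mathrm{SL}_2(\Z[\sqrt2])$, $\mathrm{SL}_2(\Z[1/p])$ and the simple groups of Burger and Mozes \cite{BMz}. The theorem has the following algebraic consequence.

\begin{cor}\label{cor:comm}
Let $\Lambda$ be ME to a product of $n\ge2$ groups in $\cc$. Then a finite index subgroup of $\Lambda$ either has an infinite commensurated subgroup of infinite index, or is, modulo a finite normal subgroup, a lattice in a product of $n$ simple Lie groups of rank one.
\end{cor}

We turn to actions. As in \cite{MS}, a \emph{probability $\Gamma$-space} is an essentially free measure-preserving action on a standard probability space, and WOE stands for weakly (that is, stably) orbit equivalent. An action of $\Gamma_1\times\dots\times\Gamma_n$ is \emph{irreducible} if each $\prod_{j\ne i}\Gamma_j$ is ergodic. A group is ICC if its nontrivial conjugacy classes are infinite. Torsion-free groups in $\cc$ are ICC \cite[7.11]{MS}.

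The following construction produces WOE actions. Let $\Gamma$ and $\Delta$ be lattices in an lcsc group $G$, let $X$ be a probability $\Gamma$-space, and let $\varphi:X\to G/\Delta$ be measurable and $\Gamma$-equivariant. Put
\[\widetilde X=\{(x,g)\in X\times G:\varphi(x)=g\Delta\},\qquad X^\varphi=\Gamma\bs\widetilde X .\]
Right multiplication makes $X^\varphi$ a probability $\Delta$-space that is WOE to $X$ (Lemma~\ref{lem:twist}). When $X=G/\Delta$, this is the example which shows that the superrigidity theorem of Monod and Shalom fails without mild mixing \cite[2.22]{MS}. We prove that it fails in no other way.

\begin{thm}[OE superrigidity -- no mixing assumption]\label{thm:OE}
Let $\Gamma=\Gamma_1\times\dots\times\Gamma_n$ be a product of $n\geq2$ ICC groups in $\cc\cup\cb$, and let $X$ be an irreducible probability $\Gamma$-space. Let $\Lambda$ be any countable group and $Y$ any ergodic probability $\Lambda$-space. Then $Y$ is WOE to $X$ if and only if there are
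\begin{enumerate}
\item[(i)] lcsc groups $G_i$, without nontrivial compact normal subgroups, that contain $\Gamma_i$ as a lattice;
\item[(ii)] a finite index subgroup $\Lambda_0<\Lambda$ and a homomorphism $\rho:\Lambda_0\to G=\prod G_i$ with finite kernel $K$, whose image $\Delta$ is a lattice projecting densely to each $G_i$;
\item[(iii)] a measurable $\Gamma$-map $\varphi:X\to G/\Delta$;
\end{enumerate}
such that $Y$ is induced from a $\Lambda_0$-space $Y_0$ with $K\bs Y_0\cong X^\varphi$ as $\Delta$-spaces.
\end{thm}

Call two actions \emph{virtually conjugate} if they are induced from actions of finite index subgroups that become isomorphic after division by finite normal subgroups.

\begin{cor}\label{cor:super}
In Theorem~\ref{thm:OE}, assume that every lcsc group containing one of the $\Gamma_i$ as a lattice has a compact open normal subgroup. Then every ergodic action WOE to $X$ is virtually conjugate to $X$.
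\end{cor}

By Bader, Furman and Sauer \cite[Theorem~E]{BFS2}, the assumption holds for the fundamental groups of closed manifolds of dimension $d\ge5$, with curvature in $[-(1+\frac1{d-1})^2,-1]$, that are not homeomorphic to hyperbolic manifolds. The Gromov--Thurston manifolds provide examples. \emph{Every} irreducible action of a product of such groups is therefore superrigid.

If mild mixing is kept, it is irreducibility that can be dropped. Recall that $(Y,\nu)$ is \emph{mildly mixing} if $\nu(\lambda_rA\triangle A)\to0$ along a sequence $\lambda_r\to\infty$ only when $A$ is null or conull.

\begin{thm}[OE superrigidity -- no irreducibility assumption]\label{thm:mild}
Let $\Gamma$ be as in Theorem~\ref{thm:OE} and let $X$ be any ergodic probability $\Gamma$-space. Suppose that $X$ is WOE to a mildly mixing probability $\Lambda$-space $Y$. Then there is a homomorphism $\rho:\Lambda\to\Gamma$ with finite kernel $K$ and finite index image such that $X$ is induced from the $\rho(\Lambda)$-space $K\bs Y$.
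\end{thm}

Theorems 1.9 and 1.10 of \cite{MS} concern the case where $X$ is irreducible and the factors are torsion-free and in $\cc$. The results of \cite{MS} on amenable radicals admit a parallel extension.

\begin{thm}[ME rigidity -- radicals]\label{thm:rad}
Let $M\lhd\Gamma$ be amenable with $\Gamma/M\in\cc$, and let $\Lambda$ be any countable group ME to $\Gamma$. Then there are a unimodular lcsc group $G$ that is ME to $\Gamma/M$ and a homomorphism $\Lambda\to G$ with dense image, such that the translation action of $\Lambda$ on $G$ is amenable.

If $\Gamma/M$ is ICC and $M$ is ergodic on $\Lambda\bs\Sigma$ for some coupling $\Sigma$, then $G$ can be chosen to contain $\Gamma/M$ as a lattice.
\end{thm}

The proofs begin, as in Furman \cite{F} and in \cite{MS}, by composing a coupling $\Sigma$ with its opposite. In those papers one then reads off a homomorphism from $\Lambda$ to a target known in advance. Here the target has to be constructed. Let $Z$ be the quotient of $\Sigma$ by all factors of $\Gamma$ but one. After passing to finite index, we find a strictly positive $\Lambda$-invariant kernel on $Z\times Z$ with integrable rows and columns. We show that the closure of $\Lambda$, acting on the Hilbert space spanned by the rows, is locally compact. This is an infinite measure counterpart of Mackey's description of actions with discrete spectrum \cite{Mc}.

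\medskip
\noindent\emph{Related results.}
When $\Lambda$ is itself a product, prime factorization theorems were proved in \cite{MS} for $\cc$, and by Sako \cite{S} and Ding--Drimbe \cite{DD} for bi-exact groups. Section~\ref{sec:split} adapts the arguments of \cite{MS} and \cite{S}. Drimbe, Hoff and Ioana \cite{DHI} described the tensor decompositions of $L(\Lambda)$ for ICC groups $\Lambda$ that are ME to products of hyperbolic groups. Superrigidity with no assumption on $Y$ was known for special actions, such as Bernoulli actions \cite{P}, and for special factors that are themselves ME rigid \cite{Ki,GH}. See also \cite{D} for product actions. The extensions of \cite{MS} to right-angled Artin groups \cite{HHI} and graph products \cite{EH} use mild mixing to reach arbitrary $\Lambda$. For hyperbolic factors, the quasi-isometric analogue of Theorem~\ref{thm:ME} is due to Margolis \cite{Mr}, following Kleiner--Leeb and Ahlin. His proof also constructs locally compact completions, by geometric means.

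\section{Discussion and applications of the main results}\label{sec:disc}

\subsection{Couplings}
Measure spaces are standard and $\sigma$-finite, and null sets are neglected. A \emph{coupling} of unimodular lcsc groups $G$ and $H$ is a nonzero measure space $(\Sigma,m)$ with commuting measure-preserving actions, such that $\Sigma\cong G\times X$ as a $G$-space and $\Sigma\cong H\times Y$ as an $H$-space, where $X$ and $Y$ have finite measure. The groups are ME if a coupling exists. This is an equivalence relation \cite[Appendix~A]{BFS1}. It is unaffected by finite index subgroups and finite kernels.

If a countable group $\Gamma$ has a fundamental domain $D$ in $\Sigma$, the quotient $\Gamma\bs\Sigma$ carries the measure of $D$. The associated \emph{retraction} is the equivariant map $\chi:\Sigma\to\Gamma$ equal to $e$ on $D$. Countable ME groups have an ergodic coupling \cite[2.2]{F}. Ergodic probability spaces $X$ for $\Gamma$ and $Y$ for $\Lambda$ are WOE if and only if $X\cong\Lambda\bs\Sigma$ and $Y\cong\Gamma\bs\Sigma$, up to normalization, for some coupling $\Sigma$ \cite[2.12]{MS}.

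\subsection{Reformulation of the main results}
We treat two settings together.
\begin{itemize}
\item[(P)] $\Gamma=\Gamma_1\times\dots\times\Gamma_n$ with each $\Gamma_i$ an ICC group in $\cc\cup\cb$. Put $N_i=\prod_{j\ne i}\Gamma_j$.
\item[(R)] $M\lhd\Gamma$ is amenable and $\Gamma/M$ is an ICC group in $\cc$. Put $n=1$ and $N_1=M$.
\end{itemize}
In both cases write $Q_i=\Gamma/N_i$. All the results above follow from one statement.

\begin{thm}\label{thm:main}
In setting {\rm(P)} or {\rm(R)}, let $\Sigma$ be an ergodic coupling of $\Gamma$ with a countable group $\Lambda$. There are a subgroup $\Lambda_0<\Lambda$ of index at most $n!$, a $\Gamma\times\Lambda_0$-invariant set $\Sigma_0$ with $\Sigma=\bigsqcup_{\lambda\in\Lambda/\Lambda_0}\lambda\Sigma_0$, and for each $i$:
\begin{itemize}
\item a noncompact unimodular lcsc group $G_i$ without nontrivial compact normal subgroups, and a homomorphism $\rho_i:\Lambda_0\to G_i$ with dense image;
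\item a coupling $\Sigma_i$ of $Q_i$ with $G_i$, and a measure-preserving $Q_i\times\Lambda_0$-equivariant map $\Phi_i:N_i\bs\Sigma_0\to\Sigma_i$.
\end{itemize}
They have the following properties.
\begin{enumerate}
\item[(a)] In setting {\rm(P)}, $\rho=(\rho_i)$ has finite kernel and its image is a lattice in $G=\prod G_i$.
\item[(b)] In setting {\rm(R)}, the action of $\Lambda$ on $G_1$ is amenable.
\item[(c)] If $N_i$ is ergodic on $\Lambda\bs\Sigma$, then $Q_i$ is a lattice in $G_i$ and $\Sigma_i=G_i$ with the two translation actions.
\item[(d)] If $Q_i\in\cc$, then $G_i$ is totally disconnected or a finite extension of a connected simple Lie group of rank one.
\end{enumerate}
\end{thm}

The ICC assumption is only a normalization: every group in $\cc\cup\cb$ has a finite normal subgroup with ICC quotient in the same class (Corollary~\ref{cor:icc}).

Some assumption on the factors is necessary, since $\Z$ is ME to $\Z\times\Z$ and is not a lattice in a product of two noncompact groups. We do not classify the totally disconnected groups that are ME to a given factor, and we do not claim a converse to Theorem~\ref{thm:rad}.

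\subsection{Applications}

\begin{proof}[Proof of Theorems~\ref{thm:ME} and~\ref{thm:rad}]
Divide each $\Gamma_i$ by a finite normal subgroup, or enlarge $M$ by a finite group, so as to be in setting (P) or (R). Apply Theorem~\ref{thm:main} to an ergodic coupling. For the last assertion of Theorem~\ref{thm:rad}, use the given coupling, which is ergodic, and (c).

It remains to prove that (ii) implies (i) in Theorem~\ref{thm:ME}. A product of couplings of $\Gamma_i$ with $G_i$ is a coupling of $\prod\Gamma_i$ with $\prod G_i$, and hence with any lattice in $\prod G_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:comm}]
If every $G_i$ is a finite extension of a simple Lie group, pass to the identity components. Otherwise some $G_i$ has a compact open subgroup $U$, and $\rho_i^{-1}(U)$ is commensurated in $\Lambda_0$. It has infinite index because $\rho_i$ has dense image in a noncompact group. It is infinite because it maps onto a lattice in the noncompact open subgroup $U\times\prod_{j\ne i}G_j$.
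\end{proof}

\begin{lemma}\label{lem:twist}
The space $X^\varphi$ has finite measure, and it is a probability $\Delta$-space WOE to $X$ after normalization.
\end{lemma}

\begin{proof}
Give $\widetilde X$ the measure of $X$ times counting measure on the fibres. Then $\Gamma\times\Delta$ acts freely, each of the two groups has a fundamental domain, and $\widetilde X/\Delta=X$. Let $\nu$ be the image of this measure on $G$. We must show that $\nu(\Gamma\bs G)<\infty$.

Let $\Gamma\times\Delta$ act on $(G\times G,\mathrm{Haar}\otimes\nu)$ by $(h,g)\mapsto(h\gamma^{-1},\gamma g\delta^{-1})$. Its covolume is $\mathrm{covol}(\Gamma)\,\nu(G/\Delta)=\mathrm{covol}(\Gamma)$. The measure-preserving change of variables $(h,g)\mapsto(hg,g)$ turns the action into $(h,g)\mapsto(h\delta^{-1},\gamma g\delta^{-1})$, whose covolume is $\mathrm{covol}(\Delta)\,\nu(\Gamma\bs G)$. Hence $\nu(\Gamma\bs G)$ is finite and $\widetilde X$ is a coupling.
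\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:OE}]
Sufficiency follows from Lemma~\ref{lem:twist} and \cite[2.13]{MS}. Conversely, let $\Sigma$ be a coupling with quotients $X$ and $Y$, and apply Theorem~\ref{thm:main}. Then $X=\Lambda_0\bs\Sigma_0$, and $Y$ is induced from $Y_0=\Gamma\bs\Sigma_0$. By (c), after composing the $\Phi_i$ with inversion, we have a map $\Psi:\Sigma_0\to G$ with
\begin{equation}\label{eq:Psi}
\Psi((\gamma,\lambda)\sigma)=\gamma\,\Psi(\sigma)\,\rho(\lambda)^{-1}.
\end{equation}
It descends to $\varphi:X\to G/\Delta$. The map $\sigma\mapsto(\Lambda_0\sigma,\Psi(\sigma))$ identifies $K\bs\Sigma_0$ with $\widetilde X$. Dividing by $\Gamma$ gives $K\bs Y_0\cong X^\varphi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:super}]
The groups $G_i$ are discrete, so $\Gamma$ and $\Delta$ have finite index in $G$. By ergodicity, $\varphi$ takes its values in the $\Gamma$-orbit of one point $g\Delta$. Both $X$ and $X^\varphi$ are then induced from the action of $\Gamma\cap g\Delta g^{-1}$ on $\varphi^{-1}(g\Delta)$; for $X^\varphi$ this group is embedded in $\Delta$ by conjugation.
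\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mild}]
Apply Theorem~\ref{thm:main}. The set $\Gamma\bs\Sigma_0\subseteq Y$ is invariant under the infinite group $\Lambda_0$, so mild mixing gives $\Lambda_0=\Lambda$.

Fix $i$. There is a sequence $\lambda_r\to\infty$ with $\rho_i(\lambda_r)\to e$. Otherwise $\rho_i$ would have finite kernel and $G_i$ would be discrete. The lattice $\rho(\Lambda)$ would then meet the open subgroup $\prod_{j\neq i}G_j$ in a finite lattice, although this subgroup is noncompact.

The space $\Gamma_i\bs\Sigma_i$ is a factor of $Y$, and $G_i$ acts continuously on its measure algebra. By mild mixing it is a point. Thus $\Sigma_i\cong\Gamma_i$, and $G_i$ is a finite index subgroup of $\Gamma_i$ acting by right translations. We obtain $\rho:\Lambda\to\Gamma$ with finite kernel $K$ and finite index image, and $\Psi:\Sigma\to\Gamma$ satisfying \eqref{eq:Psi}. The set $\Psi^{-1}(e)$ is a copy of $Y$. The fibre of $X\to\Gamma/\rho(\Lambda)$ over the trivial coset is therefore $K\bs Y$.
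\end{proof}

\section{Background in bounded cohomology}\label{sec:bg}

Let $(\pi,\cH)$ be a unitary representation of a countable group $\Gamma$; all Hilbert spaces are separable. The space $\hb^2(\Gamma,\pi)$ consists of the bounded equivariant cocycles $\Gamma^3\to\cH$, modulo coboundaries of bounded equivariant maps $\Gamma^2\to\cH$. For lcsc groups, continuous cochains define $\hcb^2$. A representation is \emph{mixing} if its coefficients vanish at infinity. A closed subgroup that fixes a nonzero vector in a mixing representation is compact.

Let $\Sigma$ be a coupling of $\Gamma$ with a countable group $\Lambda$. Denote by $\Ind_\Sigma\pi$ the representation of $\Lambda$ by translations on the $\Gamma$-equivariant maps $f:\Sigma\to\cH$ with $\|f\|\in L^2(\Gamma\bs\Sigma)$. Given a retraction $\chi:\Sigma\to\Gamma$, a cocycle $\kappa$ for $\Gamma$ induces the cocycle
\begin{equation}\label{eq:ind}
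(\lambda_0,\lambda_1,\lambda_2)\longmapsto\Big[\sigma\mapsto\kappa\big(\chi(\lambda_0^{-1}\sigma),\chi(\lambda_1^{-1}\sigma),\chi(\lambda_2^{-1}\sigma)\big)\Big].
\end{equation}
We use the following results, which rest on the work of Burger and Monod \cite{BM,M}.

\begin{thm}[{\cite[3.6, 3.8, 3.7, 4.4]{MS}}]\label{thm:bg}\leavevmode
\begin{enumerate}
\item[(i)] If $\pi$ factors through a quotient $Q$ of $\Gamma$, then the inflation $\hb^2(Q,\pi)\to\hb^2(\Gamma,\pi)$ is injective.
\item[(ii)] If $M\lhd\Gamma$ is amenable, then $\hb^2(\Gamma,\cH)\cong\hb^2(\Gamma/M,\cH^M)$.
\item[(iii)] If $\Gamma=\prod\Gamma_i$ and $\hb^2(\Gamma,\pi)\ne0$, then $\prod_{i\ne j}\Gamma_i$ fixes a nonzero vector for some $j$.
\item[(iv)] Formula \eqref{eq:ind} defines an injection $\hb^2(\Gamma,\pi)\to\hb^2(\Lambda,\Ind_\Sigma\pi)$.
\end{enumerate}
\end{thm}

\section{Strong rigidity of self-couplings}\label{sec:split}

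We work in setting (P) or (R), with an ergodic coupling $\Sigma$ of $\Gamma$ with $\Lambda$. Put $Y=\Gamma\bs\Sigma$ and $Z_i=N_i\bs\Sigma$, so that $Q_i\bs Z_i=Y$.

\subsection{Thin sets}

\begin{defi}
Let $Z,Z'$ be measure-preserving $\Lambda$-spaces. A measurable subset of $Z\times Z'$ is \emph{thin} if it is invariant under the diagonal action and almost all its slices, in both directions, have finite measure.
\end{defi}

Let $E_{ji}$ be the essential union of the thin subsets of $Z_j\times Z_i$; it is the union of countably many of them. Since $Q_j\times Q_i$ permutes the thin sets, $E_{ji}$ is the preimage of a $\Lambda$-invariant set $R_{ji}\subseteq Y\times Y$. The flip exchanges $R_{ji}$ and $R_{ij}$.

\begin{lemma}\label{lem:kernel}
{\rm(i)} There is a $\Lambda$-invariant function $k:Z_j\times Z_i\to[0,1]$ with $\{k>0\}=E_{ji}$ whose row and column integrals are all at most $1$.

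{\rm(ii)} For almost every $(y,y',y'')$, if $(y,y')\in R_{ij}$ and $(y',y'')\in R_{jl}$, then $(y,y'')\in R_{il}$.
\end{lemma}

\begin{proof}
(i) The measure of a slice of a thin set is an invariant function of the base point. Cutting along level sets of these functions, we can write $E_{ji}=\bigcup_{r\geq1} A_r$, where $A_r$ is thin and all its slices have measure at most some $C_r\ge1$. Take $k=\sum2^{-r}C_r^{-1}1_{A_r}$.

(ii) Choose such kernels $k$ for $E_{ij}$ and $k'$ for $E_{jl}$, and set
\[k''(z,z'')=\int k(z,z')k'(z',z'')\,dz'.\]
This function is invariant, with row and column integrals at most $1$. The sets $\{k''>\varepsilon\}$ are therefore thin. By Fubini's theorem, $k''(z,z'')>0$ for almost every triple with $k(z,z')k'(z',z'')>0$.
\end{proof}

\subsection{Matching the factors}

\begin{prop}\label{prop:perm}
For almost every $(y,y')\in Y\times Y$ there is a permutation $t$ of $\{1,\dots,n\}$ such that $(y,y')\in R_{j,t(j)}$ for all $j$.
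\end{prop}

\begin{proof}
The space $\Omega=\Lambda\bs(\Sigma\times\Sigma)$ is a coupling of $\Gamma$ with itself, and so is each of its nonnull $\Gamma\times\Gamma$-invariant subsets. We refer to the two actions as the first and the second.

A \emph{right $(j,i)$-set} is a nonnull $N_j\times N_i$-invariant set $A\subseteq\Omega$ such that $(e,q)A\cap A=\varnothing$ for all $q\in Q_i$ outside some finite set $F$. A \emph{left $(j,i)$-set} is defined in the same way, with $(q,e)$ and $q\in Q_j$. Both notions are stable under translation by $\Gamma\times\Gamma$.

Modulo $\{e\}\times N_i$, a right $(j,i)$-set meets each orbit of the second $Q_i$-action in at most $|F|$ points. It thus has finite measure modulo $\{e\}\times N_i$. Viewed as a $\Lambda$-invariant subset of $Z_j\times Z_i$, its slices in $Z_i$ have measure at most $|F|\,m(Y)$. It follows that the intersection of a right and a left $(j,i)$-set is thin.

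Suppose that the proposition fails on a nonnull invariant set $\Omega'\subseteq\Omega$. If $\Omega'$ contains a right or left set, we may replace it with the union of the translates of that set. After finitely many such steps, for each $(j,i)$ either $\Omega'$ contains no right $(j,i)$-set or it is covered by the translates of one, and likewise for left sets. Write $j\to i$ if right $(j,i)$-sets cover $\Omega'$, and $j\leftarrow i$ if left $(j,i)$-sets do. We reach a contradiction if we find a permutation $t$ with $j\to t(j)$ and $j\leftarrow t(j)$ for all $j$. Below, representations are induced through $\Omega'$ from the second copy of $\Gamma$ to the first.

\smallskip
\emph{Step 1. If $\pi$ is a mixing representation of $Q_i$ and $N_j$ fixes a nonzero vector $f$ of $\Ind_{\Omega'}\pi$, then $j\to i$.}
Let $v\ne0$ be an essential value of $f$, and let $B$ be the open ball of radius $\|v\|/4$ about $v$. By mixing, $\pi(q)B\cap B\neq\varnothing$ for only finitely many $q$. Hence $f^{-1}(B)$ is a right $(j,i)$-set.

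\smallskip
\emph{Step 2. If $Q_i\in\cc$, then $j\to i$ for some $j$.}
Take a mixing representation $\pi$ with $\hb^2(Q_i,\pi)\ne0$. Parts (i) and (iv) of Theorem~\ref{thm:bg} give $\hb^2(\Gamma,\Ind_{\Omega'}\pi)\neq0$. By part (iii) in setting (P), or part (ii) in setting (R), some $N_j$ fixes a nonzero vector. Now apply Step~1.

Together with its mirror image, this settles setting (R). From now on we are in setting (P).

\smallskip
\emph{Step 3. For every $j$ there is $i$ with $j\to i$.}
Suppose that this fails for some $j$. Let $X'$ be the finite measure quotient of $\Omega'$ by the second action. For each $i$ we construct maps $\beta^i_r:\Omega'\to\Prob(\Gamma_i)$, equivariant for the second action, such that
\begin{equation}\label{eq:asym}
\|\beta^i_r(s\omega)-\beta^i_r(\omega)\|_1\longrightarrow0\quad\text{in measure on }X'\qquad(s\in\Gamma_j).
\end{equation}
Here and below $s\omega$ denotes the first action.

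Assume first that $\Gamma_i\in\cc$. By Step~2, $l\to i$ for some $l$, and necessarily $l\neq j$. Enumerate a family of right $(l,i)$-sets covering $\Omega'$. Given $\omega$, take the first set $A$ in the list for which $\{q\in\Gamma_i:(e,q^{-1})\omega\in A\}$ is nonempty, and let $\beta^i_r(\omega)$ be the uniform measure on this finite set. This map is equivariant, and it is invariant under $N_l\supseteq\Gamma_j$.

Assume next that $\Gamma_i\in\cb$, with $b$ as in \eqref{eq:b}. By Step~1, $N_j$ fixes no nonzero vector of $\Ind_{\Omega'}\ell^2(\Gamma_i)=L^2((\{e\}\times N_i)\bs\Omega')$. The closed convex hull of any $N_j$-orbit therefore contains $0$. For a set $A$ of finite measure in this quotient we deduce $\inf_{a\in N_j}m(aA\cap A)=0$. Let $\chi_i$ be the $i$-th component of a retraction for the second action. Letting $A$ increase to the whole quotient, we find $a_r\in N_j$ such that the functions
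\[u_r(\omega)=\chi_i(\omega)^{-1}\chi_i(a_r\omega)\]
on $X'$ tend to infinity in measure. Set $\beta^i_r(\omega)=\chi_i(\omega)\,b(u_r(\omega))$. For $s\in\Gamma_j$, put $v(\omega)=\chi_i(\omega)^{-1}\chi_i(s\omega)$. Since $s$ commutes with $a_r$,
\[u_r(s\omega)=v(\omega)^{-1}u_r(\omega)\,v(a_r\omega).\]
The functions $v\circ a_r$ on $X'$ all have the same distribution, so \eqref{eq:b} gives \eqref{eq:asym}.

Now let $f_r(\omega)=\prod_i\beta_r^i(\omega)(e)^{1/2}$. By equivariance, $\|f_r\|^2_{L^2(\Omega')}=m(X')$. By \eqref{eq:asym}, the $f_r$ are almost invariant under the first action of $\Gamma_j$. That action has a fundamental domain, so $L^2(\Omega')$ is a multiple of the regular representation. Thus $\Gamma_j$ is amenable, a contradiction.

\smallskip
\emph{Step 4. If $j\to i$ and $l\leftarrow i$, then $j=l$.}
Choose a right $(j,i)$-set $A$ and a left $(l,i)$-set $B$ with $A\cap B$ nonnull. Choose an infinite sequence $\gamma_r\in\Gamma_l$ such that the sets $(\gamma_r,e)B$ are pairwise disjoint. If $l\ne j$, then $\gamma_r\in N_j$, so the sets $(\gamma_r,e)(A\cap B)$ lie in $A$. Modulo $\{e\}\times N_i$ they are disjoint and have the same positive measure, whereas $A$ has finite measure. This is impossible.

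\smallskip
By Step~3, choose $t$ with $j\to t(j)$ for all $j$. By the mirror image of Step~3, for each $i$ there is $l(i)$ with $l(i)\leftarrow i$. Step~4 gives $l(t(j))=j$. So $t$ is a permutation and $j\leftarrow t(j)$, as required.
\end{proof}

\begin{cor}\label{cor:sub}
There are $\Lambda_0$ of index at most $n!$ and a $\Gamma\times\Lambda_0$-invariant set $\Sigma_0$ with $\Sigma=\bigsqcup_{\Lambda/\Lambda_0}\lambda\Sigma_0$, such that each $(N_i\bs\Sigma_0)\times(N_i\bs\Sigma_0)$ is a countable union of thin sets for $\Lambda_0$.
\end{cor}

\begin{proof}
The relation $R=\bigcap_iR_{ii}$ is invariant and symmetric, and it is transitive almost everywhere by Lemma~\ref{lem:kernel}. Hence its slices satisfy $R_y=R_{y'}$ for almost every $(y,y')\in R$.

Fix a generic $y_0$. By Proposition~\ref{prop:perm}, $Y$ is partitioned into at most $n!$ sets $P_t$ such that $(y_0,y)\in R_{j,t(j)}$ for all $y\in P_t$ and all $j$. Lemma~\ref{lem:kernel} gives $P_t\times P_t\subseteq R$. So the equivariant map $y\mapsto R_y$, from $Y$ to its measure algebra, is constant on each $P_t$, with a value containing $P_t$.

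This map therefore has at most $n!$ level sets, and each of them, say $Y_0$, satisfies $Y_0\times Y_0\subseteq R$. By ergodicity, $\Lambda$ permutes the level sets transitively. Let $\Lambda_0$ be the stabilizer of $Y_0$ and let $\Sigma_0$ be the preimage of $Y_0$.
\end{proof}

Note that $\Sigma_0$ is an ergodic coupling of $\Gamma$ with $\Lambda_0$, and that $\Lambda_0\bs\Sigma_0=\Lambda\bs\Sigma$.

\section{Locally compact completions}\label{sec:compl}

This section contains the main construction. It uses Proposition~\ref{prop:conj}, whose proof is independent of Sections \ref{sec:split}--\ref{sec:proof}.

\begin{thm}\label{thm:compl}
Let $\Sigma$ be an ergodic coupling of countable groups $\Gamma$ and $\Lambda$. Let $Q=\Gamma/N$ be an ICC group in $\cc\cup\cb$, and put $Z=N\bs\Sigma$. Assume that $Z\times Z$ is a countable union of thin sets. Then there are
\begin{itemize}
\item a noncompact unimodular lcsc group $G$ without nontrivial compact normal subgroups, and $\rho:\Lambda\to G$ with dense image;
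\item a coupling $S$ of $Q$ with $G$, and a measure-preserving $Q\times\Lambda$-map $Z\to S$.
\end{itemize}
\end{thm}

\subsection{The group}
As in Lemma~\ref{lem:kernel}, there is an invariant kernel $0<k\le1$ on $Z\times Z$ with row and column integrals at most $1$. Its rows $\xi_z=k(z,\cdot)$ belong to the real Hilbert space $L^2(Z)$, and $\xi_{\lambda z}=\lambda\xi_z$. Let $\mu$ be the image of $m$ under $z\mapsto\xi_z$. By the Schur test, the integral operator with kernel $k$ is a contraction. This says that $\int\langle\zeta,\eta\rangle^2d\mu(\zeta)\le\|\eta\|^2$, whence
\begin{equation}\label{eq:bessel}
\mu\{\zeta:\langle\zeta,\eta\rangle\geq\varepsilon\}<\infty\qquad(\eta\in L^2(Z),\ \varepsilon>0).
\end{equation}
In particular $\mu$ is locally finite away from $0$. Let $T$ be its support in $L^2(Z)\smallsetminus\{0\}$. This is a $\Lambda$-invariant Polish space of full measure. It consists of nonnegative functions, and the strictly positive ones are conull, hence dense, in $T$.

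Let $\cH_0$ be the closed span of $T$. Let $G_0$ be the closure of the image of $\Lambda$ in the orthogonal group of $\cH_0$, for the strong topology. It is a Polish group preserving $T$.

Put $S_0=T^Q$. The diagonal action of $G_0$ on $S_0$ is continuous and commutes with the shift action of $Q$. The map
\[p:Z\to S_0,\qquad p(z)=(\xi_{q^{-1}z})_{q\in Q},\]
is $Q\times\Lambda$-equivariant. The measure $m_0=p_*m$ is locally finite, since its image in one coordinate is $\mu$.

The measure $m_0$ is $G_0$-invariant. Indeed, if $\lambda_r\to g$ and $U$ is open, Fatou's lemma gives $m_0(g^{-1}U)\le\liminf m_0(\lambda_r^{-1}U)=m_0(U)$. The same applies to $g^{-1}$, and locally finite measures that agree on open sets are equal. It follows that $\mu$ is $G_0$-invariant as well.

\begin{lemma}\label{lem:lc}
For $\xi,\xi'\in T$ and $\varepsilon>0$, the set $\{g\in G_0:\langle g\xi,\xi'\rangle\ge\varepsilon\}$ is compact. The group $G_0$ is locally compact and acts properly on $S_0$.
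\end{lemma}

\begin{proof}
We first make an observation:
\begin{itemize}
\item[$(*)$] if $\zeta\in T$, $\eta\in\cH_0$ and $\liminf\langle g_r\zeta,\eta\rangle>0$, then $\{g_r\zeta\}$ is relatively compact.
\end{itemize}
For small $\delta$ and large $r$, the balls of radius $\delta$ about $g_r\zeta$ lie in one set of the form \eqref{eq:bessel}. They all have the same positive measure, so no infinite family of them is disjoint. Thus $\{g_r\zeta\}$ is totally bounded, which proves $(*)$.

Now let $\langle g_r\xi,\xi'\rangle\ge\varepsilon$ for all $r$. By $(*)$ we may assume that $g_r\xi$ converges to some $\eta$. If $\zeta\in T$ is strictly positive, then
\[\langle g_r\zeta,\eta\rangle\longrightarrow\langle\zeta,\xi\rangle>0,\]
so $\{g_r\zeta\}$ is relatively compact by $(*)$. These $\zeta$ span a dense subspace of $\cH_0$. Hence a subsequence of $(g_r)$ converges strongly. The same argument applies to the inverses, since $\langle g_r^{-1}\xi',\xi\rangle\ge\varepsilon$. The limit is therefore invertible and belongs to $G_0$. This proves the first assertion.

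Taking $\xi'=\xi$ and $\varepsilon<\|\xi\|^2$ gives a compact neighbourhood of $e$. Finally, if $\zeta_r\to\xi$ and $g_r\zeta_r\to\xi'$ in $T$, then $\langle g_r\xi,\xi'\rangle\to\|\xi'\|^2>0$, so $(g_r)$ is relatively compact. Thus the action on $T$ is proper, and so is the action on $S_0$.
\end{proof}

Since $m_0$ is inner regular, properness implies that the representation of $G_0$ on $L^2(S_0)$ is mixing.

\subsection{The coupling}

\begin{lemma}\label{lem:free}
Let $p':Z\to S'$ be a measure-preserving $Q\times\Lambda$-map to a $\sigma$-finite space. Then $Q$ acts freely on $S'$, with a fundamental domain of finite measure.
\end{lemma}

\begin{proof}
Take an integrable function $f>0$ on $S'$. Since $Q$ has a fundamental domain in $Z$ and $f\circ p'$ is integrable, $\sum_qf(qs)<\infty$ for almost every $s$. So stabilizers are finite, and on almost every orbit $f$ attains its maximum on a finite set.

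The stabilizer defines a $\Gamma$-equivariant map from $\Lambda\bs\Sigma$ to the countable set of finite subgroups of $Q$. Its distribution is finite and invariant under conjugation, so it is carried by subgroups with finitely many conjugates. These are trivial because $Q$ is ICC.

Using a Borel order, select one point in each finite set of maxima. We obtain a fundamental domain. Its preimage is a fundamental domain in $Z$, so it has finite measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compl}]
By Lemmas \ref{lem:lc} and \ref{lem:free}, $(G_0,S_0)$ is a completion in the sense of Definition~\ref{def:compl}. By Proposition~\ref{prop:conj}, a compact normal subgroup $W\lhd G_0$ contains the support of every conjugation-invariant probability measure on $G_0$. Put $G=G_0/W$ and $S=W\bs S_0$. Then $G$ has no nontrivial compact normal subgroup, since the Haar measure of its preimage would be conjugation-invariant.

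The image measure $m_S$ on $S$ is $\sigma$-finite, as one sees by averaging a positive integrable function over $W$. By Lemma~\ref{lem:free}, $Q$ has a fundamental domain of finite measure in $S$.

\emph{The action of $G$ is free.} The stabilizer in $G_0$ of $s\in S_0$ is compact and depends only on $Qs$. Average the Haar probability measures of these stabilizers over the finite $G_0$-invariant measure on $Q\bs S_0$. The result is conjugation-invariant, hence carried by $W$. So almost every stabilizer lies in $W$, and $G$ acts freely on a conull invariant subset of $S$.

The action is also proper, so it has a Borel transversal. We can thus write $S=G\times X_S$, with $m_S$ the product of a left Haar measure and a $\sigma$-finite measure $\mu_S$. The commuting action of $Q$ has the form
\begin{equation}\label{eq:cocycle}
q(g,x)=(g\,a(q,x)^{-1},qx)
\end{equation}
for a cocycle $a:Q\times X_S\to G$.

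\emph{The group $G$ is unimodular and $\mu_S$ is finite.} The map $\Sigma\to X_S$ is $\Lambda$-invariant. It sends the normalized measure of $\Lambda\bs\Sigma$ to an ergodic $Q$-invariant probability measure $\mu'$ equivalent to $\mu_S$. By \eqref{eq:cocycle}, the product of a \emph{right} Haar measure with $\mu'$ is $Q$-invariant. Its density $h$ with respect to $m_S$ is therefore a function on $Q\bs S$, and $h(gs)=\operatorname{mod}(g)^{-1}h(s)$, where $\operatorname{mod}$ is the modular function.

The distribution of $\log h$ on $Q\bs S$ is a finite measure on the line, invariant under translation by each $\log\operatorname{mod}(g)$. Hence $\operatorname{mod}=1$. Then $d\mu'/d\mu_S$ is $Q$-invariant, hence constant, and $\mu_S$ is finite.

Thus $S$ is a coupling of $Q$ with $G$. It has infinite measure because $Q$ is infinite, so $G$ is noncompact.
\end{proof}

\section{Superrigidity}\label{sec:proof}

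We now prove Theorem~\ref{thm:main}. Take $\Lambda_0$ and $\Sigma_0$ from Corollary~\ref{cor:sub}, and apply Theorem~\ref{thm:compl} to each $N_i\bs\Sigma_0$. This gives $G_i$, $\rho_i$, $\Sigma_i=G_i\times X_i$ and $\Phi_i$. Put $\bar X=\prod X_i$ and write
\[\Phi=(\Phi_i)=(\psi,\theta):\Sigma_0\longrightarrow\prod\Sigma_i=G\times\bar X .\]
The group $\Gamma$ acts on $G\times\bar X$ as in \eqref{eq:cocycle}, with a cocycle $a$. We do not assert that $\Phi$ preserves the product measure; only the individual $\Phi_i$ are known to preserve measure.

\subsection{Products}
We prove (a). Let $D_i\subseteq\Sigma_i$ be a fundamental domain for $\Gamma_i$. Then $D=\Phi^{-1}(\prod D_i)$ is a fundamental domain for $\Gamma$ in $\Sigma_0$, and $\Phi_i$ sends the measure of $D$ to that of $D_i$.

Let $C\subseteq G$ be compact. By continuity of the representation of $G_i$ on $L^2(\Sigma_i)$, there are finite sets $F_i\subseteq\Gamma_i$ such that
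\[m(g_iD_i\smallsetminus F_iD_i)<m(D)/2n\qquad\text{for all }g=(g_i)\in C.\]
With $F=\prod F_i$, it follows that $m(\lambda D\cap FD)\ge m(D)/2$ whenever $\rho(\lambda)\in C$. Since $\Lambda_0$ has a fundamental domain and $D$, $FD$ have finite measure, only finitely many $\lambda$ satisfy this inequality. So $\rho$ has finite kernel and discrete image $\Delta$.

It remains to find an invariant probability measure on $G/\Delta$. The map $\sigma\mapsto(\psi(\sigma)^{-1}\Delta,\theta(\sigma))$ is $\Lambda_0$-invariant. It sends the normalized measure of $\Lambda_0\bs\Sigma_0$ to a probability measure $\eta$ on $G/\Delta\times\bar X$, invariant under
\[\gamma(g\Delta,x)=(a(\gamma,x)g\Delta,\gamma x).\]
The marginal of $\eta$ on $\bar X$ is a $\Gamma$-invariant joining of the $X_i$. Each $\Gamma_i$ is ergodic on $X_i$ and acts trivially on the other factors, so this joining is the product measure.

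Disintegrating $\eta$ over $\bar X$ gives $\eta_x\in\Prob(G/\Delta)$ with $\eta_{\gamma x}=a(\gamma,x)\eta_x$ almost everywhere. The map $(g,x)\mapsto g\eta_x$ is then $\Gamma$-invariant and $G$-equivariant on $\prod\Sigma_i$, almost everywhere for the product measure. Its average over $\prod(\Gamma_i\bs\Sigma_i)$, which has a finite $G$-invariant measure, is a $G$-invariant probability measure on $G/\Delta$. This proves (a).

\subsection{Radicals}
For (b), we have $\Lambda_0=\Lambda$ and $G=G_1$. By \cite{AEG}, it suffices to find a $\Lambda$-equivariant conditional expectation $L^\infty(\Lambda\times G)\to L^\infty(G)$. We compose three maps
\[L^\infty(\Lambda\times G)\longrightarrow L^\infty(\Sigma)\longrightarrow L^\infty(M\bs\Sigma)\longrightarrow L^\infty(G).\]
The first is pull-back by $(\chi',\psi)$, where $\chi':\Sigma\to\Lambda$ is a retraction. The second is averaging with an invariant mean on $M$. The third is the conditional expectation for $\psi:M\bs\Sigma\to G$, which exists because the image measure is a Haar measure. Each map is positive, unital, $\Lambda$-equivariant and $L^\infty(G)$-linear. This proves (b).

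\subsection{End of the proof}
For (c), note that $X_i$ is a factor of $\Lambda_0\bs\Sigma_0=\Lambda\bs\Sigma$ on which $N_i$ acts trivially. If $N_i$ is ergodic, then $X_i$ is a point. So $\Sigma_i=G_i$, and by \eqref{eq:cocycle} the group $Q_i$ acts by right translations through a homomorphism to $G_i$. This action has a fundamental domain of finite positive measure. The homomorphism is therefore injective and its image is a lattice.

Finally, (d) is Proposition~\ref{prop:lie} below.\qed

\section{Groups in the classes $\cc$ and $\cb$ and their completions}\label{sec:classes}

This section uses nothing from Sections \ref{sec:split}--\ref{sec:proof}. Let $\Sigma$ be a coupling of countable groups $\Gamma$ and $\Lambda$, and let $Q=\Gamma/N$.

\begin{defi}\label{def:compl}
A \emph{completion} $(G,S)$ consists of an lcsc group $G$, a homomorphism $\rho:\Lambda\to G$, a measure-preserving $Q\times G$-space $S$ and a measure-preserving $Q\times\Lambda$-map $p:N\bs\Sigma\to S$. We require that $L^2(S)$ be mixing for $G$, and that $Q$ have a fundamental domain $D\subseteq S$ of finite measure.
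\end{defi}

Fix a completion, and let $\chi:S\to Q$ be the retraction associated with $D$.

\begin{lemma}\label{lem:class}
If $Q\in\cc$, there are a mixing continuous unitary representation $V$ of $G$ and a bounded continuous equivariant cocycle $c:G^3\to V$ whose pull-back to $\Lambda$ is nonzero in $\hb^2(\Lambda,V)$.
\end{lemma}

\begin{proof}
Let $\kappa$ represent a nonzero class in $\hb^2(Q,\pi)$, with $\pi$ mixing. Let $V$ be the space of $Q$-equivariant maps $S\to\cH_\pi$ that are square integrable on $D$. The vectors $f_{A,v}=\sum_q1_{qA}\pi(q)v$, with $A\subseteq D$ and $v\in\cH_\pi$, span a dense subspace, and
\[\langle gf_{A,v},f_{A',v'}\rangle=\sum_q m(gqA\cap A')\,\langle\pi(q)v,v'\rangle .\]
Each weight $m(gqA\cap A')$ tends to $0$ as $g\to\infty$, and their sum is at most $m(A')$. As $\pi$ is mixing, so is $V$.

Define $c$ by formula \eqref{eq:ind}, with $G$ and $S$ in place of $\Lambda$ and $\Sigma$. It is bounded, continuous and equivariant. Composition with $p$ embeds $V$ in $\Ind_\Sigma\pi$, and $\chi\circ p$ lifts to a retraction $\Sigma\to\Gamma$. Under this embedding, the pull-back of $c$ is the cocycle induced from the inflation of $\kappa$ to $\Gamma$. It is nontrivial by Theorem~\ref{thm:bg}\,(i) and (iv).
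\end{proof}

\subsection{Conjugation-invariant measures}
Such measures enter the rigidity of couplings in \cite{F}, \cite[\S6]{MS} and \cite{BFS1}. In our situation they are confined to a compact subgroup.

\begin{prop}\label{prop:conj}
If $Q\in\cc\cup\cb$, then a compact normal subgroup of $G$ contains the support of every conjugation-invariant probability measure on $G$.
\end{prop}

\begin{proof}
By second countability, there is one such measure $\nu$ whose support contains all the others; take a countable convex combination. The closed subgroup $W$ generated by this support is normal. Suppose that $W$ is not compact.

The measures $\nu_r=\frac1r\sum_{l=1}^r\nu^{*l}$ are conjugation-invariant. In any continuous unitary representation, the mean ergodic theorem shows that averaging over $\nu_r$ converges strongly to the projection on the $W$-fixed vectors. In a mixing representation it therefore converges strongly to $0$.

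\emph{The case $Q\in\cc$.} Take $c$ from Lemma~\ref{lem:class} and put
\[h_r(g_0,g_1)=\int_G\big(c(g_0,ug_0,ug_1)-c(g_0,g_1,ug_1)\big)\,d\nu_r(u).\]
These cochains are uniformly bounded, and they are equivariant because $\nu_r$ is conjugation-invariant. Apply the cocycle identity to $(g_0,ug_0,ug_1,ug_2)$, $(g_0,g_1,ug_1,ug_2)$ and $(g_0,g_1,g_2,ug_2)$. This gives
\[dh_r(g_0,g_1,g_2)=\int_Gu\,c(g_0,g_1,g_2)\,d\nu_r(u)-c(g_0,g_1,g_2),\]
which tends to $-c(g_0,g_1,g_2)$. Pull back to the countable group $\Lambda$ and pass to a pointwise weak limit of a subsequence of $(h_r)$. We obtain a bounded equivariant primitive of the pull-back of $-c$, a contradiction.

\emph{The case $Q\in\cb$.} Take $b$ as in \eqref{eq:b} and define
\[\beta_r:S\to\Prob(Q),\qquad\beta_r(s)=\int_Gb(\chi(us))\,d\nu_r(u).\]
If $A\subseteq S$ has finite measure and $F\subseteq Q$ is finite, then $\int m(uA\cap FD)\,d\nu_r(u)\to0$. In other words, $\chi(us)$ tends to infinity in measure for $\nu_r\otimes m|_A$. We claim that for $q\in Q$ and $g\in G$,
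\begin{equation}\label{eq:two}
\|\beta_r(qs)-q\beta_r(s)\|_1\to0\quad\text{and}\quad\|\beta_r(gs)-\beta_r(s)\|_1\to0
\end{equation}
in measure on sets of finite measure. The first limit follows from \eqref{eq:b}. For the second, conjugation-invariance gives
\[\beta_r(gs)=\int b(\chi(gus))\,d\nu_r(u)=\int b\big(\chi(us)\,v(us)\big)\,d\nu_r(u),\]
where $v(s)=\chi(s)^{-1}\chi(gs)$ is a function on $Q\bs S$. Since $G$ preserves the finite measure of $Q\bs S$, the distribution of $s\mapsto v(us)$ on any translate of $D$ is independent of $u$. So \eqref{eq:b} applies again.

Let $X\subseteq\Sigma$ be a fundamental domain for $\Lambda$, and let $\tau_r\in\Prob(Q)$ be the average of $\beta_r\circ p$ over $X$. For $\gamma\in\Gamma$ and $x\in X$ we have $\gamma x=\lambda(x)x'$, where $\lambda:X\to\Lambda$ is measurable and $x\mapsto x'$ is a measure-preserving bijection of $X$. Hence \eqref{eq:two} gives $\|\gamma\tau_r-\tau_r\|_1\to0$. Thus $Q$ is amenable, a contradiction.
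\end{proof}

\begin{cor}\label{cor:icc}
Every group $Q$ in $\cc$ (respectively $\cb$) has a finite normal subgroup $W$ such that $Q/W$ is ICC and in $\cc$ (respectively $\cb$).
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:conj} with $\Gamma=\Lambda=G=Q$ and $\Sigma=S=Q$. A finite normal subgroup $W$ contains all finite conjugacy classes, so $Q/W$ is ICC. For $\cc$, use Theorem~\ref{thm:bg}\,(ii). For $\cb$, compose $b$ with a section $Q/W\to Q$ and with the projection $\Prob(Q)\to\Prob(Q/W)$.
\end{proof}

\subsection{The identity component}

\begin{prop}\label{prop:lie}
Let $Q\in\cc$, and let $(G,S)$ be a completion in which $S$ is a coupling of $Q$ with $G$. Assume that $G$ has no nontrivial compact normal subgroup. Then $G$ is totally disconnected or a finite extension of a connected simple Lie group of rank one.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:class}, $\hcb^2(G,V)\ne0$ for a mixing representation $V$. Parts (ii) and (iii) of Theorem~\ref{thm:bg} hold for lcsc groups and $\hcb^2$, and restriction to an open subgroup of finite index is injective; see \cite{BM,M}, and \cite{Ka} for groups that are not compactly generated. In particular the amenable radical of $G$ fixes a nonzero vector. It is therefore compact, hence trivial.

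By \cite[3.3.3]{BM}, $G$ then has an open subgroup of finite index of the form $L_1\times\dots\times L_r\times H$. Here the $L_j$ are connected noncompact simple Lie groups whose product is $G^\circ$, and $H$ is the centralizer of $G^\circ$, which is totally disconnected. By the product formula, all of these factors but one fix a nonzero vector, so they are compact.

If $r=0$ we are done. Otherwise $r=1$, and $H$ is compact and normal, hence trivial. A lattice in $L_1$ is then ME to $Q$, so it belongs to $\cc$ \cite[7.6]{MS}. Lattices in simple Lie groups of higher rank are not in $\cc$ \cite[7.10\,(v)]{MS}, so $L_1$ has rank one.
\end{proof}

\end{document}
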